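\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ap}{Ap}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\res}{res}

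\title{Every monomial curve in four-space is smoothable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Reduced curve singularities in $\CC^3$ are smoothable by a theorem of Schaps, whereas Buchweitz found monomial curves of larger embedding dimension that are not. In the first case not covered by Schaps, Eisenbud--Schreyer recently showed that a monomial curve in $\CC^4$ need not have a smoothing of negative weight. We prove that every monomial curve in $\CC^4$ is nevertheless smoothable, as is the closure in $\CC^4$ of any one-dimensional algebraic subgroup of the torus. It follows that the bound on the residue proposed by Herzog--Hibi--Stamate holds for all numerical semigroups with four generators. The proof deforms arcs in Nakamura's $G$-Hilbert schemes for a sequence of finite abelian subgroups of $\GL(3,\CC)$.
\end{abstract}

\maketitle
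\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A numerical semigroup $H=\langle n_0,\dots,n_d\rangle$ determines the \emph{monomial curve} $X_H=\Spec\CC[H]$, which is the image in $\CC^{d+1}$ of the map $\tau\mapsto(\tau^{n_0},\dots,\tau^{n_d})$. The question of which monomial curves can be smoothed goes back to Pinkham~\cite{Pinkham74}, who proved that $H$ is the Weierstrass semigroup of a point on a smooth projective curve if and only if $X_H$ has a smoothing of negative weight. For three generators there is no difficulty: a reduced curve singularity in $\CC^3$ is cut out by the maximal minors of a matrix, and Schaps~\cite{Schaps77} showed that one obtains a smoothing by perturbing the entries.

In higher embedding dimension the picture changes. Mumford~\cite{Mumford75} discovered that curve singularities need not be smoothable, and dimension counts in the style of Pinkham and Greuel~\cite{Pinkham74,Greuel82} produce non-smoothable curves already in $\CC^4$. The first monomial examples are due to Buchweitz~\cite{Buchweitz80}; one of them has semigroup $\langle 13,14,15,16,17,18,20,22,23\rangle$. We refer to Greuel~\cite{Greuel19} and Stevens~\cite{Stevens25} for accounts of these results.

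We study the first case that lies between the two, that of monomial curves in $\CC^4$. Here there is no determinantal format to perturb, and Bresinsky~\cite{Bresinsky75} showed that the number of equations is unbounded. Smoothings have been found for special classes of semigroups: the symmetric ones, the almost complete intersections \cite{Waldi80}, the families treated by Komeda~\cite{Komeda82} and by Del Padrone--Oneto--Tamone~\cite{DOT11}, and those of genus less than $13$ \cite{ES26}. These smoothings all have negative weight. Such a strategy cannot succeed in general, because Eisenbud--Schreyer~\cite{ES26} proved that $\langle 6,9,13,16\rangle$ and infinitely many other four-generated semigroups are not Weierstrass semigroups.

Our main result settles the smoothing problem for all monomial curves in $\CC^4$. The proof passes through reducible curves, so we state the result in the generality in which it is proved.

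\begin{theorem}[Smoothability in embedding dimension four]
\label{thm:main}
Let $T\subset(\CC^\times)^4$ be a closed algebraic subgroup of dimension one, not necessarily connected. Every singularity of the closure of $T$ in $\CC^4$ is smoothable. In particular:
\begin{enumerate}
\item[(i)] the monomial curve of every numerical semigroup with four generators is smoothable; and
\item[(ii)] the affine cone over every finite subgroup of the dense torus of $\mathbb{P}^3$ is smoothable.
\end{enumerate}
\end{theorem}

To explain the method, project the curve to one of the four coordinate axes. This exhibits it as a flat family of $G$-clusters in $\CC^3$ for a finite abelian subgroup $G\subset\GL(3,\CC)$. It is therefore pulled back from the universal family along an arc in a toric chart of the $G$-Hilbert scheme of Nakamura~\cite{Nakamura01}, and this arc is given by a lattice point $w$ in the cone of the chart. If $w$ is the sum of two nonzero lattice points of the cone, then the arc can be moved so that the singularity breaks into two smaller ones of the same kind (see Proposition~\ref{prop:split}). The underlying idea is not new. It is a form of the separation of branch data for abelian covers \cite{Pardini91,Tonini14}, and it is close to Komeda's use of toric varieties \cite{Komeda82} and to Altmann's deformations from Minkowski sums \cite{Altmann95}.

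The substance of the proof is that this process never gets stuck, provided that we are allowed to choose a new axis, and hence a new group $G$, at every stage. There are two reasons for this. First, each chart is either affine space or a conifold (see Proposition~\ref{prop:charts}), so $w$ splits unless it lies on a ray of the fan. This description of the charts was established by Nakamura~\cite{Nakamura01} for $G\subset\SL(3,\CC)$, and by K\k{e}dzierski~\cite{Kedzierski11} and Kaijima~\cite{Kaijima26} for terminal and canonical quotients respectively, while B\'ar\'any--Scarf~\cite{BS98} studied the corresponding real cones for generic $4\times3$ matrices. We need the integral statement for arbitrary $G$, so we give a direct proof. Second, the lattice points defined by the four projections cannot all lie on rays (see Proposition~\ref{prop:axis}).

By combining Theorem~\ref{thm:main} with a semicontinuity argument of Buchweitz, we obtain inequalities for the semigroup itself. Write $g(H)$ for the number of gaps of $H$, write $F$ for the largest gap, and write $n(H)$ for the number of elements of $H$ less than $F$. Let $K_H=\{F-a\mid a\in\ZZ\setminus H\}$ be the canonical ideal and $kK_H$ its $k$-fold sumset. The \emph{residue} $\res(H)$ is the colength of the trace of the canonical module of $\CC[H]$.

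\begin{corollary}[Powers of the canonical ideal]
\label{cor:residue}
Every numerical semigroup $H$ with four generators satisfies:
\begin{enumerate}
\item[(i)] $|kK_H\setminus H|\leq k\big(g(H)-n(H)\big)$ for all $k\geq1$; and
\item[(ii)] $\res(H)\leq g(H)-n(H)$.
\end{enumerate}
\end{corollary}

Herzog--Hibi--Stamate~\cite{HHS21} asked whether (ii) holds for every numerical semigroup, and they proved it for three generators. Herzog--Kumashiro~\cite{HK22} proved it for Cohen--Macaulay type at most three and found a counterexample of type five. Corollary~\ref{cor:residue} answers the question for four generators, where the type is unbounded.

Theorem~\ref{thm:main} does not decide which four-generated semigroups are Weierstrass semigroups, nor does it address five generators; we return to both points in Section~\ref{sec:open}.

A word on notation: for an integer vector $v$, we write $v=v^+-v^-$ where $v^+$ and $v^-$ are nonnegative with disjoint supports. The relation $u\leq u'$ is taken entry by entry, and $u<u'$ means that $u\leq u'$ and $u\neq u'$. The standard basis vectors are denoted $e_j$, and $0\in\NN$.

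\section{Background}

\subsection{Smoothings}
A \emph{smoothing} of a reduced complex curve germ $(X,0)$ is a flat deformation over a disc whose fibres over all nonzero points are smooth. We use two standard facts.

\begin{theorem}[Schaps~\cite{Schaps77}]
\label{thm:schaps}
Every reduced curve germ of embedding dimension at most three is smoothable.
\end{theorem}

\begin{lemma}
\label{lem:versal}
Let $(X,0)$ be a reduced curve germ. Suppose that it has a flat deformation over a disc such that, for all small $\eps\neq0$, every singular point of the fibre over $\eps$ is smoothable. Then $(X,0)$ is smoothable.
\end{lemma}
\begin{proof}
This is a consequence of openness of versality \cite{Flenner81,Greuel19}: a sufficiently small representative $\mathcal{X}\to B$ of the semiuniversal deformation of $(X,0)$ induces, at each point of $B$, a versal deformation of the multigerm formed by the singular points of the fibre. Thus a point of $B$ lies in the closure of the locus $B^\circ$ of smooth fibres whenever all singularities of its fibre are smoothable. The given deformation supplies such points arbitrarily close to $0\in B$, so $0$ lies in the closure of $B^\circ$. Since $B\setminus B^\circ$ is analytic, there is a map from a disc to $B$ that sends the origin to $0$ and all other points to $B^\circ$.
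\end{proof}

\subsection{Lattice curves}
\label{sec:latticecurves}
We call a sublattice $\Lambda\subset\ZZ^4$ \emph{positive} if it has rank three and is orthogonal to a vector with strictly positive entries. Coordinates on $\ZZ^4$ are indexed by $0,1,2,3$. Let $Q$ be the image of $\NN^4$ in $\ZZ^4/\Lambda$, and let $q_j\in Q$ be the image of $e_j$. The \emph{lattice curve} of $\Lambda$ is
\[
X_\Lambda:=\Spec\CC[Q]\subset\CC^4.
\]
It is the closure of the subgroup $\Spec\CC[\ZZ^4/\Lambda]$ of $(\CC^\times)^4$, so it is reduced and it is smooth away from the origin. If $\Lambda$ is the lattice of all relations among the generators of $H=\langle n_0,n_1,n_2,n_3\rangle$, then $Q\cong H$ and $X_\Lambda=X_H$.

Deleting the $j$th coordinate maps $\Lambda$ isomorphically onto a sublattice of $\ZZ^3$ of finite index $r_j$. By Cramer's rule, $\Lambda$ is orthogonal to $(r_0,r_1,r_2,r_3)$. In particular, $Q$ is graded by $\deg q_j=r_j$. Our induction will be on the \emph{size}
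\[
\nu(\Lambda):=r_0+r_1+r_2+r_3.
\]

It is useful to single out the coordinate $0$. Given a sublattice $L\subset\ZZ^3$ of finite index $r$, write $N=\{b\in\QQ^3\mid b\cdot v\in\ZZ\text{ for all }v\in L\}$ for the dual lattice. Each $b\in N$ with strictly positive entries defines a positive lattice
\begin{equation}
\label{eqn:Lambdab}
\Lambda_b:=\{(-b\cdot v,\,v)\mid v\in L\}\quad\text{of size}\quad \nu(\Lambda_b)=r(1+b_1+b_2+b_3).
\end{equation}
Every positive lattice $\Lambda$ has this form: take $L$ to be its image after deleting the coordinate $0$, and take $b=\frac{1}{r_0}(r_1,r_2,r_3)$.

\subsection{$G$-graphs}
\label{sec:Ggraphs}
We recall a construction of Nakamura~\cite{Nakamura01} in the Gr\"obner form given by Craw--Maclagan--Thomas~\cite{CMT07}. Fix a sublattice $L\subset\ZZ^3$ of finite index $r$ and a term order on $\NN^3$. For $u\in\NN^3$, let $\overline{u}$ be the least element of $(u+L)\cap\NN^3$. The set
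\[
\Gamma:=\{\overline{u}\mid u\in\NN^3\}
\]
contains one representative of each class in $\ZZ^3/L$, and if $u\in\Gamma$ and $0\leq u'\leq u$ then $u'\in\Gamma$. It is a \emph{$G$-graph} for the diagonal group $G=\Hom(\ZZ^3/L,\CC^\times)$. Put $s(u):=u-\overline{u}$, and let $S\subset L$ be the monoid generated by the vectors $s(u)$ for $u\in\NN^3$. We write
\[
S^\vee:=\{b\in N\mid b\cdot v\geq0\text{ for all }v\in S\}.
\]

The monoid $S$ generates the group $L$, because $v=s(v^+)-s(v^-)$ for $v\in L$. The identity
\begin{equation}
\label{eqn:cocycle}
s(u+u')=s(u)+s(\overline{u}+u')
\end{equation}
shows that $S$ is generated by the finitely many vectors $s(u+e_j)$ with $u\in\Gamma$. Moreover $S\cap-S=\{0\}$, since each nonzero element of $S$ is positive for the extension of the term order to $\ZZ^3$. It follows that $S$ is generated by the finite set $\cB$ of its \emph{indecomposable} elements, that is, the nonzero elements that are not the sum of two nonzero elements of $S$.

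The variety $\Spec\CC[S]$ is a chart of Nakamura's $G$-Hilbert scheme. All we require of the universal family is the following explicit description. Write $\bx^u=x^{u_1}y^{u_2}z^{u_3}$. The monoid $S+\NN^3$ is the disjoint union of the sets $u+S$ for $u\in\Gamma$, so the algebra
\begin{equation}
\label{eqn:universal}
A:=\CC[S+\NN^3]=\bigoplus_{u\in\Gamma}\CC[S]\cdot\bx^u
\end{equation}
is a free $\CC[S]$-module of rank $r$, generated as a $\CC[S]$-algebra by $x,y,z$. Over the dense torus $\Spec\CC[L]$, the map $\Spec A\to\Spec\CC[S]$ is the isogeny $\Spec\CC[\ZZ^3]\to\Spec\CC[L]$, so it is \'etale there.

\section{The charts of the $G$-Hilbert scheme}

This section determines the monoid $S$ for an arbitrary lattice $L\subset\ZZ^3$ of finite index and an arbitrary term order.

\subsection{Short vectors}
Let $\alpha,\beta,\gamma$ be the least positive integers such that $\alpha e_1$, $\beta e_2$ and $\gamma e_3$ do not lie in $\Gamma$. We say that $v\in L$ is \emph{short} if $|v_1|<\alpha$, $|v_2|<\beta$ and $|v_3|<\gamma$.

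\begin{lemma}
\label{lem:short}
Let $v\in L$ and $h\in\cB$.
\begin{enumerate}
\item[(i)] If $v^-\in\Gamma$, then $v\in S$.
\item[(ii)] If $v$ is short, then $v\in S$ or $-v\in S$.
\item[(iii)] If $v\in S\setminus\{0,h\}$, then $(v-h)^+\notin\Gamma$. If in addition $v-h$ is short, then $v-h\in S\setminus\{0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i) we have $v=s(v^+)$. For (ii), there are only three coordinates, so one of $v^\pm$ has at most one nonzero entry. That vector lies in $\Gamma$ because $v$ is short, and (i) applies. For (iii), we have $h-v\notin S$ because $h$ is indecomposable. Now apply (i) and (ii) to $h-v$.
\end{proof}

Note that part (iii) applies whenever $v$ is an element of $\cB\setminus\{h\}$ or a sum of two elements of $\cB$.

\subsection{Indecomposable elements}
We next show that $\cB$ has at most six elements.

\begin{lemma}
\label{lem:types}
For every $h\in\cB$, we have $h^-\in\Gamma$, and $h^+$ is a minimal element of $\NN^3\setminus\Gamma$ with respect to $\leq$. The support of $h^+$ has one or two elements, and it determines $h$.
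\end{lemma}
\begin{proof}
We have $h=s(u)$ for some $u\notin\Gamma$. Choose a minimal element $m\leq u$ of $\NN^3\setminus\Gamma$. Then $s(u)=s(m)+s(\overline{m}+u-m)$ by \eqref{eqn:cocycle}, so $h=m-\overline{m}$. If $m$ and $\overline{m}$ both had a positive $j$th entry, then $m-e_j$ and $\overline{m}-e_j$ would be distinct elements of $\Gamma$ in the same class. Hence $h^+=m$ and $h^-=\overline{m}$.

Since $\cB$ generates $L$, there exists $h'\in\cB\setminus\{h\}$. If all three entries of $h$ were positive, then $(h'-h)^+<(h')^+$ and so $(h'-h)^+\in\Gamma$, contrary to Lemma~\ref{lem:short}(iii). Finally, suppose that $h^+$ and $(h')^+$ have the same support. If this support has one element, then $h^+=(h')^+$ by minimality, giving $h=h'$. If it has two elements, then $h$ and $h'$ are short and their corresponding entries never have opposite signs. Hence $h'-h$ is short, so it lies in $S\setminus\{0\}$ by Lemma~\ref{lem:short}(iii), and $h'$ is decomposable. Both conclusions are absurd.
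\end{proof}

Accordingly, we may write
\[
\cB\subseteq\{P_x,P_y,P_z,M_x,M_y,M_z\},
\]
where the monomial with exponent $P_x^+$ involves only $x$, the monomial with exponent $M_x^+$ involves precisely $y$ and $z$, and similarly for the others. For example,
\[
P_x=(\alpha,-p,-q)\quad\text{and}\quad M_z=(a,b,-c),
\]
where $(0,p,q)\in\Gamma$, $0<a<\alpha$, $0<b<\beta$ and $0\leq c<\gamma$. We use such bounds below without comment. The next lemma holds equally after any permutation of the coordinates.

\begin{lemma}
\label{lem:adjacent}
Suppose that $\cB$ contains $P_x=(\alpha,-p,-q)$ and $M_z=(a,b,-c)$. Then:
\begin{enumerate}
\item[(i)] $c>q$, $\;b+p\geq\beta$ and $(\alpha-a,0,c-q)\notin\Gamma$; and
\item[(ii)] $\cB$ does not contain $P_y$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:short}(iii), neither the positive part nor the negative part of
\[
P_x-M_z=(\alpha-a,\;-b-p,\;c-q)
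\]
lies in $\Gamma$. Since $0<\alpha-a<\alpha$, the statement about the positive part forces $c>q$. The negative part is then $(0,b+p,0)$, and (i) follows.

For (ii), suppose that $P_y=(-p',\beta,-q')$ lies in $\cB$. Exchanging $x$ and $y$ in (i) gives $a+p'\geq\alpha$. Thus the first two entries of
\[
P_x+P_y-M_z=(\alpha-p'-a,\;\beta-p-b,\;c-q-q')
\]
are at most zero, and the third is less than $\gamma$. The positive part of this vector therefore lies in $\Gamma$, contrary to Lemma~\ref{lem:short}(iii).
\end{proof}

\subsection{Affine space or a conifold}

\begin{proposition}
\label{prop:charts}
Either $\cB$ is a basis of $L$, or $\cB=\{h_1,h_2,h_3,h_4\}$ where $h_1+h_2=h_3+h_4$.
\end{proposition}
\begin{proof}
The set $\cB$ generates $L$, so it is a basis if it has at most three elements. Otherwise, Lemma~\ref{lem:adjacent}(ii) leaves two possibilities up to a permutation of the coordinates.

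\smallskip
\noindent\textsc{Case 1:} $\cB=\{P_x,M_x,M_y,M_z\}$. Write
\[
P_x=(\alpha,-p,-q),\quad M_z=(a,b,-c),\quad M_y=(a',-b',c'),\quad M_x=(-a'',b'',c'').
\]
Lemma~\ref{lem:adjacent}(i), applied to $P_x$ with each of $M_z$ and $M_y$, gives
\begin{equation}
\label{eqn:case1}
c>q,\qquad b+p\geq\beta,\qquad b'>p,\qquad c'+q\geq\gamma.
\end{equation}
Consider the vector
\[
v:=M_y+M_z-P_x=(a+a'-\alpha,\;b+p-b',\;c'+q-c).
\]
By \eqref{eqn:case1} we have $0<v_2<b$ and $0<v_3<c'$. In particular $c-q<c'$. The vector $(\alpha-a,0,c-q)$ does not lie in $\Gamma$, so it is not strictly less than $M_y^+=(a',0,c')$. Therefore $\alpha-a>a'$, that is, $-\alpha<v_1<0$. Thus $v$ is short, and $v\in S\setminus\{0\}$ by Lemma~\ref{lem:short}(iii).

We claim that $d:=v-M_x$ is zero. Suppose otherwise. Then $d^+\notin\Gamma$ by Lemma~\ref{lem:short}(iii). Since $d_1<\alpha$, $d_2<\beta$ and $d_3<\gamma$, at least two entries of $d$ are positive.

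If $d_1>0$ and $d_2>0$, consider
\[
P_x+M_x-M_y=M_z-d=(a-d_1,\;b-d_2,\;c''-c'-q).
\]
The third entry is negative by \eqref{eqn:case1}, so the positive part is strictly less than $M_z^+$ and hence lies in $\Gamma$. This contradicts Lemma~\ref{lem:short}(iii). The case where $d_1>0$ and $d_3>0$ is excluded by exchanging $y$ and $z$.

It remains to treat $d_1\leq0$ and $d_2,d_3>0$. Then $b''<v_2<b$, so $(M_x-M_z)^+=(0,0,c+c'')$. This does not lie in $\Gamma$, so $c+c''\geq\gamma>c'$ and hence
\[
d_3=c'+q-c-c''<q.
\]
Symmetrically, $d_2<p$. But then $d^+\leq(0,p,q)$, so $d^+\in\Gamma$, a contradiction. This proves the claim, and we have $P_x+M_x=M_y+M_z$.

\smallskip
\noindent\textsc{Case 2:} $\cB=\{P_x,P_y,M_x,M_y\}$. This time write
\[
P_x=(\alpha,-p,-q),\quad M_y=(a,-b,c),\quad P_y=(-p',\beta,-q'),\quad M_x=(-a',b',c').
\]
Lemma~\ref{lem:adjacent}(i), applied to the pairs $(P_x,M_y)$ and $(P_y,M_x)$, gives
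\begin{equation}
\label{eqn:case2}
b>p,\qquad c+q\geq\gamma,\qquad a'>p',\qquad c'+q'\geq\gamma.
\end{equation}
We claim that the vector
\[
d:=P_x+M_x-P_y-M_y=\big((\alpha-a)-(a'-p'),\;(b-p)-(\beta-b'),\;(c'+q')-(c+q)\big)
\]
is zero. Its entries are differences of two numbers in the intervals $(0,\alpha)$, $(0,\beta)$ and $[\gamma,2\gamma)$ respectively, so $d$ is short. If $d\neq0$, then by Lemma~\ref{lem:short}(ii) we may assume that $d\in S\setminus\{0\}$, after exchanging the roles of $x$ and $y$ if necessary.

Suppose first that $a>p'$. In the vector
\[
M_x-d=P_y+M_y-P_x=(a-p'-\alpha,\;\beta-b+p,\;c+q-q'),
\]
the first entry is greater than $-\alpha$, while the other two are positive by \eqref{eqn:case2}. It therefore lies in $S\setminus\{0\}$ by Lemma~\ref{lem:short}(i), so $M_x$ is decomposable, a contradiction.

Suppose instead that $a\leq p'$. Since $(p',0,q')\in\Gamma$ and $(a,0,c)\notin\Gamma$, we have $q'<c$. Now consider
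\[
P_x-d=P_y+M_y-M_x=\big(a+a'-p',\;(\beta-b')-b,\;(c-q')-c'\big).
\]
The first entry lies in $(0,a']$, and the other two are differences of two numbers in $[0,\beta)$ and $[0,\gamma)$ respectively. This vector is therefore short, so it lies in $S\setminus\{0\}$ by Lemma~\ref{lem:short}(iii). Then $P_x$ is decomposable, which is again a contradiction. Hence $P_x+M_x=P_y+M_y$.
\end{proof}

\begin{corollary}
\label{cor:rays}
Let $w\in S^\vee$ be nonzero. Either $w$ is the sum of two nonzero elements of $S^\vee$, or $w$ is orthogonal to two linearly independent elements of $\cB$.
\end{corollary}
\begin{proof}
It suffices to find generators of the monoid $S^\vee$ that each have the second property. If $\cB$ is a basis, take the dual basis. Otherwise, any three of $h_1,\dots,h_4$ form a basis of $L$, and evaluation on $\cB$ identifies $S^\vee$ with $\{k\in\NN^4\mid k_1+k_2=k_3+k_4\}$. This monoid is generated by $(1,0,1,0)$, $(1,0,0,1)$, $(0,1,1,0)$ and $(0,1,0,1)$.
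\end{proof}

\begin{example}
Let $L=\{v\in\ZZ^3\mid v_1+2v_2+3v_3\equiv0\bmod 4\}$, with a term order that refines the weight $(5,6,7)$. This is the data obtained from the semigroup $\langle4,5,6,7\rangle$. Then $\Gamma=\{0,e_1,e_2,e_3\}$, and $\cB$ consists of
\[
P_x=(2,-1,0),\quad M_x=(-1,1,1),\quad P_z=(0,-1,2),\quad M_z=(1,1,-1).
\]
We have $P_x+M_x=P_z+M_z$, so the chart is a conifold.
\end{example}

\section{Smoothing lattice curves}

\subsection{Splitting an arc}
Keep the notation of Section~\ref{sec:Ggraphs}. Each $b\in S^\vee$ defines a homomorphism $\CC[S]\to\CC[t]$ by $\bx^v\mapsto t^{b\cdot v}$. Pulling back the family \eqref{eqn:universal} gives a curve
\[
Y_b:=\Spec\big(A\otimes_{\CC[S]}\CC[t]\big)\subset\CC^4
\]
with coordinates $t,x,y,z$. It is finite and flat over the $t$-line and \'etale over $t\neq0$. In particular, $Y_b$ is reduced and its singular points lie over $t=0$.

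\begin{lemma}
\label{lem:Yb}
The entries of every $b\in S^\vee$ are nonnegative. Moreover:
\begin{enumerate}
\item[(i)] if they are all positive, then $Y_b$ is the lattice curve of $\Lambda_b$; and
\item[(ii)] otherwise, $Y_b$ has embedding dimension at most three at every point.
\end{enumerate}
\end{lemma}
\begin{proof}
The vector $re_j$ lies in $S$ by Lemma~\ref{lem:short}(i), so $b_j\geq0$. If $b_1=0$, say, then $x^r=t^{rb_1}=1$ on $Y_b$. Thus $x$ is locally constant, which gives (ii).

For (i), the vectors $(0,v)$ and $(b\cdot v,0)$ have the same class in $\ZZ^4/\Lambda_b$ for every $v\in L$. There is therefore a homomorphism
\[
A\otimes_{\CC[S]}\CC[t]\longrightarrow\CC[\ZZ^4/\Lambda_b]
\]
that sends $t^k\bx^u$ to the class of $(k,u)$. The source has a basis consisting of the elements $t^k\bx^u$ with $k\in\NN$ and $u\in\Gamma$. These have distinct classes, so the map is injective. Its image is generated by the images of $t,x,y,z$, so it is the coordinate ring of $X_{\Lambda_b}$.
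\end{proof}

\begin{proposition}
\label{prop:split}
Let $b,c\in S^\vee$. There is a flat family of curves over $\Spec\CC[\eps]$ with fibre $Y_{b+c}$ over $\eps=0$, such that every singularity of every other fibre is analytically isomorphic to a singularity of $Y_b$ or of $Y_c$.
\end{proposition}
\begin{proof}
Pull back the family \eqref{eqn:universal} along the homomorphism
\[
\CC[S]\longrightarrow\CC[t,\eps],\qquad \bx^v\longmapsto t^{b\cdot v}(t-\eps)^{c\cdot v}.
\]
The resulting algebra is free over $\CC[t,\eps]$, so it is flat over $\CC[\eps]$, and the fibre over $\eps=0$ is $Y_{b+c}$. In the basis $\{\bx^u\mid u\in\Gamma\}$, multiplication is given by
\[
\bx^u\cdot\bx^{u'}=t^{b\cdot v}(t-\eps)^{c\cdot v}\,\bx^{u''},\quad\text{where }u''=\overline{u+u'}\text{ and }v=u+u'-u''.
\]

Fix $\eps\neq0$. A point $t\notin\{0,\eps\}$ maps to the dense torus of $\Spec\CC[S]$, so the fibre is \'etale over the $t$-line there. On a small disc around $t=0$, choose a branch of $\log(t-\eps)$. The rescaled basis $\{(t-\eps)^{-c\cdot u}\bx^u\}$ has the same multiplication table as the standard basis for $Y_b$, so the fibre is isomorphic to $Y_b$ over this disc. In the same way, over a small disc around $t=\eps$, the basis $\{t^{-b\cdot u}\bx^u\}$ and the coordinate $t-\eps$ identify the fibre with $Y_c$.
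\end{proof}

\subsection{Choosing the axis}
Let $\Lambda\subset\ZZ^4$ be a positive lattice, with monoid $Q$ as in Section~\ref{sec:latticecurves}. A \emph{factorisation} of an element of $Q$ is a preimage in $\NN^4$. The grading on $Q$ shows that $0\in Q$ has only one factorisation. The \emph{Ap\'ery set} of an index $i$ is
\[
\Ap_i:=Q\setminus(q_i+Q).
\]
It consists of the elements all of whose factorisations have $i$th entry zero, and it contains every summand of each of its elements.

\begin{definition}
An index $i\in\{0,1,2,3\}$ is \emph{good} if the differences $u-u'$, where $u$ and $u'$ are factorisations of the same element of $\Ap_i$, generate a sublattice of $\Lambda$ of rank at most one.
\end{definition}

\begin{lemma}
\label{lem:good}
Suppose that the index $0$ is good. Write $\Lambda=\Lambda_w$ as in \eqref{eqn:Lambdab}, and define $\Gamma$ and $S$ using a term order that refines the weight $w$. Then $w=b+c$ for some nonzero $b,c\in S^\vee$.
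\end{lemma}
\begin{proof}
By our choice of term order, $\overline{u}$ minimises the weight $w$ on $(u+L)\cap\NN^3$. In particular $w\in S^\vee$. Suppose that $h=u-\overline{u}$ is an element of $\cB$ with $w\cdot h=0$. Then $(0,u)$ and $(0,\overline{u})$ are factorisations of the same element of $Q$. Any factorisation $(k,u')$ of this element satisfies $u'\in u+L$ and $k=w\cdot(\overline{u}-u')\leq0$, so the element lies in $\Ap_0$. Since $0$ is good, it follows that $w$ is not orthogonal to two linearly independent elements of $\cB$. Now apply Corollary~\ref{cor:rays}.
\end{proof}

The proof of the next result uses the critical exponents of the generators, a familiar tool in the study of monomial curves in $\CC^4$ (see Bresinsky~\cite{Bresinsky88}).

\begin{proposition}
\label{prop:axis}
Every positive lattice in $\ZZ^4$ has a good index.
\end{proposition}
\begin{proof}
For each $j$, let $m_j$ be the least positive integer such that $m_jq_j$ has a factorisation other than $m_je_j$. It exists because $\Lambda$ contains a nonzero multiple of $r_ke_j-r_je_k$ for each $k\neq j$. By minimality, every other factorisation of $m_jq_j$ has $j$th entry zero. For $i\neq j$, draw an arrow $j\to i$ if $m_jq_j\notin\Ap_i$. Then at least one arrow leaves each index.

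We first record an observation. Let $v\neq0$ be the difference of two factorisations of an element of $\Ap_i$. Then $v^+$ and $v^-$ are factorisations of a summand of that element, and their supports are disjoint nonempty subsets of the three indices other than $i$. One of these supports is a single index, so:
\begin{equation}
\label{eqn:pure}
\text{one of $v^\pm$ is $me_j$, where $j\neq i$, where $m\geq m_j$, and where there is no arrow $j\to i$.}
\end{equation}

\smallskip
\noindent\textsc{Case 1:} \emph{two arrows arrive at the same index.} After relabelling, we have $2\to0$ and $3\to0$. We show that $0$ is good. Only $j=1$ can occur in \eqref{eqn:pure} for $i=0$. If there is an arrow $1\to0$, then elements of $\Ap_0$ have unique factorisations and we are done. Otherwise, choose a factorisation $u_0\neq m_1e_1$ of $m_1q_1$ and put $v_0=m_1e_1-u_0$. By subtracting a multiple of $v_0$, any factorisation of an element of $\Ap_0$ can be changed into one whose entry in position $1$ is less than $m_1$. By \eqref{eqn:pure}, each element of $\Ap_0$ has only one factorisation of this form. Hence all the differences lie in $\ZZ v_0$.

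\smallskip
\noindent\textsc{Case 2:} \emph{at most one arrow arrives at each index.} Then there are exactly four arrows, and they are of the form $j\to\pi(j)$ for a permutation $\pi$ without fixed points. Any factorisation of $m_jq_j$ other than $m_je_j$ is supported on $\pi(j)$, so
\[
m_jq_j=k_jq_{\pi(j)}\quad\text{for some }k_j\geq m_{\pi(j)}.
\]
Taking degrees gives $m_jr_j\geq m_{\pi(j)}r_{\pi(j)}$ for all $j$, and these inequalities must be equalities because $\pi$ is a permutation. Thus $k_j=m_{\pi(j)}$, and the element $m_jq_j$ is constant along each cycle of $\pi$. It follows that there is an arrow from $j$ to every other index in its cycle, so each cycle has length two. After relabelling, we have $m_0q_0=m_1q_1$ and $m_2q_2=m_3q_3$.

Again we show that $0$ is good. Put $v_0=m_2e_2-m_3e_3$. Every factorisation $u$ of an element of $\Ap_0$ has $u_1<m_1$, and after subtracting a multiple of $v_0$ it also has $u_2<m_2$. Suppose that some element of $\Ap_0$ has two distinct factorisations of this form. Applying \eqref{eqn:pure} to their difference gives a relation
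\[
mq_3=kq_1+lq_2\quad\text{with }m\geq m_3,\quad 0\leq k<m_1,\quad 0\leq l<m_2.
\]
But then $kq_1=(m_2-l)q_2+(m-m_3)q_3$, so $kq_1$ has a factorisation other than $ke_1$. This is impossible since $k<m_1$. Hence all the differences lie in $\ZZ v_0$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}
\label{thm:lattice}
For every positive lattice $\Lambda\subset\ZZ^4$, the germ $(X_\Lambda,0)$ is smoothable.
\end{theorem}
\begin{proof}
We argue by induction on the positive integer $\nu(\Lambda)$, so assume that the result holds for all positive lattices of smaller size. Permuting the coordinates does not change the size, so by Proposition~\ref{prop:axis} we may assume that the index $0$ is good. Write $\Lambda=\Lambda_w$. Lemma~\ref{lem:good} gives $w=b+c$ with $b,c\in S^\vee$ nonzero, and $X_\Lambda=Y_{b+c}$ by Lemma~\ref{lem:Yb}(i).

We claim that all singularities of $Y_b$ are smoothable. If some entry of $b$ is zero, this follows from Lemma~\ref{lem:Yb}(ii) and Theorem~\ref{thm:schaps}. Otherwise $Y_b$ is the lattice curve of $\Lambda_b$, which is smooth away from the origin. The vector $c$ is nonzero and nonnegative, so \eqref{eqn:Lambdab} gives
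\[
\nu(\Lambda_b)=\nu(\Lambda)-r(c_1+c_2+c_3)<\nu(\Lambda),
\]
and the claim holds by induction. The same argument applies to $Y_c$.

By Proposition~\ref{prop:split}, the curve $X_\Lambda$ therefore deforms to curves whose singularities are all smoothable. The result follows from Lemma~\ref{lem:versal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $T=\Spec\CC[\ZZ^4/\Lambda]$ for a lattice $\Lambda$ of rank three. Let $n\in\ZZ^4$ be a primitive vector orthogonal to $\Lambda$. The components of $T$ are translates of the image of $\tau\mapsto(\tau^{n_0},\dots,\tau^{n_3})$. If $n$ has entries of both signs, then $T$ is closed in $\CC^4$ and it is smooth. If some entry of $n$ is zero, then the corresponding coordinate is locally constant on the closure of $T$, and Theorem~\ref{thm:schaps} applies. Otherwise $\Lambda$ is positive, and Theorem~\ref{thm:lattice} applies. The curves in (i) and (ii) are of this last kind, with $n=(1,1,1,1)$ in (ii).
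\end{proof}

\subsection{An example}

\begin{example}
\label{exa:ES}
Consider the semigroup $H=\langle6,9,13,16\rangle$ of Eisenbud--Schreyer, and give $t,x,y,z$ the degrees $6,9,13,16$. Projection to the $t$-axis gives the group $G$ of type $\frac16(3,1,4)$ and the vector $w=\frac16(9,13,16)$. The monomials with exponents in $\Gamma$ are $1,x,y,z,y^2,yz$, and $\cB$ is the basis
\[
M_z=(1,1,-1),\qquad P_z=(0,-2,2),\qquad P_y=(-1,3,0).
\]
The dual basis is
\[
b=\tfrac16(6,2,2),\qquad b'=\tfrac16(3,1,4),\qquad b''=\tfrac16(0,2,2),
\]
and we have $w=b+b'+5b''$. Separating all seven summands at once gives the family
\begin{align*}
xy&=f_1z, & z^2&=f_2y^2, & y^3&=f_3x,\\
xz&=f_1f_2y, & x^2&=f_1^2f_2, & y^2z&=f_1f_2f_3,
\end{align*}
where $f_1,f_2,f_3\in\CC[t]$ are monic of degrees $1,1,5$. The monomial curve is the member with $(f_1,f_2,f_3)=(t,t,t^5)$.

The curves $Y_{b'}$ and $Y_{b''}$ are smooth, while $Y_b$ is isomorphic to the plane curve $z^2=y^2$. A general member of the family therefore has a single singular point, which is a node lying over the root of $f_1$. This node can be smoothed, so $X_H$ is smoothable by Lemma~\ref{lem:versal}.
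\end{example}

\begin{remark}
The family in Example~\ref{exa:ES} has negative weight, but no deformation of negative weight smooths $X_H$ \cite{ES26}. The appeal to Lemma~\ref{lem:versal} is the step in our argument at which control of the weight is lost, and this example shows that the loss is unavoidable.
\end{remark}

\section{Powers of the canonical ideal}

We now derive the consequences for numerical semigroups, and we finish with two questions.

\subsection{The bound on the residue}
Let $H$ be a numerical semigroup and let $R\subset\CC\{\tau\}$ be the analytic local ring of $X_H$ at the origin. The monomials $\tau^a$ for $a\in K_H$ generate a canonical module $K$ with $R\subseteq K\subseteq\CC\{\tau\}$. Writing $\ell$ for length, we have
\begin{equation}
\label{eqn:lengths}
\ell(K^k/R)=|kK_H\setminus H|\quad\text{and}\quad \ell(K/R)=g(H)-n(H).
\end{equation}
The next result is a version of the criterion of Buchweitz~\cite{Buchweitz80}; see also \cite[Section~2]{Stevens25}. We include the short proof in the form that we need.

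\begin{proposition}
\label{prop:buchweitz}
If $(X_H,0)$ is smoothable, then $\ell(K^k/R)\leq k\,\ell(K/R)$ for all $k\geq1$.
\end{proposition}
\begin{proof}
Let $\cO$ be the local ring of the total space of a smoothing over $\CC\{\eps\}$, so that $\cO/\eps\cO=R$. It is Cohen--Macaulay of dimension two with an isolated singularity, so it is a normal domain. Its canonical module $\omega$ satisfies $\omega/\eps\omega\cong K$. Choose a lift to $\omega$ of $1\in K$, and embed $\omega$ in the fraction field of $\cO$ by sending this lift to $1$. Then $\cO\subseteq\omega\subseteq\cO_{(\eps)}$, and the residue map of the discrete valuation ring $\cO_{(\eps)}$ sends $\omega$ onto $K$.

Let $\omega^{[k]}\subseteq\cO_{(\eps)}$ be the reflexive hull of $\omega^k$, and put $C_k=\omega^{[k]}/\cO$. The support of $C_k$ meets the special fibre at most in the closed point, so $C_k$ is finite over $\CC\{\eps\}$. Since $\cO$ has depth two and $\omega^{[k]}$ is torsion-free, the maximal ideal is not an associated prime of $C_k$. Hence $C_k$ is free over $\CC\{\eps\}$. At each prime of height one, the length of $C_k$ is $k$ times that of $C_1$. The rank of $C_k$ is therefore $k$ times the rank of $C_1$, which gives
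\[
\ell(C_k/\eps C_k)=k\,\ell(C_1/\eps C_1)=k\,\ell(K/R).
\]
Finally, the image $J$ of $\omega^{[k]}$ under the residue map contains $K^k$, and $J/R$ is a quotient of $C_k/\eps C_k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:residue}]
Part (i) follows from Theorem~\ref{thm:main}, Proposition~\ref{prop:buchweitz} and \eqref{eqn:lengths}. For (ii), the trace of $K$ is the ideal $K\cdot(R:K)$, and it contains $R:K$ because $1\in K$. Since $R=K:K$, we have $R:K=K:K^2$. Canonical duality and the case $k=2$ of (i) now give
\[
\res(H)\leq\ell\big((K:K)/(K:K^2)\big)=\ell(K^2/K)\leq\ell(K/R)=g(H)-n(H).\qedhere
\]
\end{proof}

\subsection{Open questions}
\label{sec:open}
Theorem~\ref{thm:main} shows that a non-smoothable monomial curve has embedding dimension at least five, and the example of Buchweitz quoted in the introduction has embedding dimension nine.

\begin{question}
What is the least embedding dimension of a non-smoothable monomial curve?
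\end{question}

The construction in Proposition~\ref{prop:split} works in any number of variables. However, Lemma~\ref{lem:short}(ii) and the observation \eqref{eqn:pure} both rest on the fact that one of two disjoint subsets of a three-element set has at most one element. In higher dimension, the charts of the $G$-Hilbert scheme need not even be normal \cite{CMT07}.

\begin{question}
Which numerical semigroups with four generators are Weierstrass semigroups?
\end{question}

By Theorem~\ref{thm:main}, the semiuniversal deformation of $X_H$ always has a smoothing component. The question is whether some smooth fibre lies over the locus of negative weight.

\end{document}
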